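\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\poly}{poly}

\title{Matchings and Unit-Capacity Flows Below Square-Root Depth\\ via Adaptive Preconditioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that solves minimum-cost flow exactly on unit-capacity directed graphs with $m$ arcs and polynomially bounded integer costs. For any fixed $\delta\in(0,7/3]$ it uses $m^{1+\delta+o(1)}$ work and $m^{1/2-\delta/14+o(1)}$ depth. The same bounds hold for bipartite matching and the assignment problem. These problems therefore admit depth polynomially below $\sqrt m$ with a work exponent arbitrarily close to $1$. On sparse graphs, the best published bounds for parallel interior point methods are about $m^{3/2}$ work and $\sqrt m$ depth.

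The core of the algorithm finds a flow that is within $k$ units of optimal in $m^{1+o(1)}$ work and $m^{o(1)}\sqrt{m/k}$ depth. It uses a recursion of adaptive preconditioners and no dynamic graph data structures. Shortest path computations then route the remaining units.
\end{abstract}

\tableofcontents

\section{Introduction}

Maximum flow and minimum-cost flow can now be computed in almost-linear time~\cite{CKL}. An early step in this direction was taken by Kyng, Peng, Sachdeva and Wang~\cite{KPSW}, who minimized smoothed $\ell_p$-norms of flows in unit-weighted graphs by recursive, adaptive preconditioning. They asked whether this scheme, perhaps driven by a homotopy, could reach exact maximum flows in such graphs.

The almost-linear time algorithms took another route. They make about $m$ updates, one after another, inside a dynamic data structure, and are not known to parallelize. Parallel interior point methods need $\Otil(m^{3/2})$ work and $\Otil(\sqrt m)$ depth on sparse graphs~\cite{LS,BGJV}. Both exponents are worse than what is known for directed shortest paths, where slightly superlinear work suffices for depth polynomially below $\sqrt m$~\cite{CFR,RHM,ABPS}.

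We show that unit-capacity flows have a trade-off of the same kind, and we obtain it by recursive adaptive preconditioning. The central problem allows demands to go unmet at unit price:
\begin{equation}\label{eq:P}
\min_{f\in[0,1]^E}\ P(f),\qquad P(f)=c^\top f+\|B^\top f-b\|_1 .
\end{equation}
Here $B$ is the incidence matrix of a directed graph, $c$ is a cost vector and $b$ is a demand vector. We solve~\eqref{eq:P} to additive error $k$ in almost-linear work and depth about $\sqrt{m/k}$.

Section~\ref{sec:results} states the results, Section~\ref{sec:related} compares them with earlier work, and Section~\ref{sec:overview} sketches the proofs. Section~\ref{sec:open} lists what we do not achieve.

\subsection{Main Results and Applications}\label{sec:results}

Throughout, the graph has $m$ arcs and at most $2m$ vertices, and parallel arcs are allowed. The dual of~\eqref{eq:P} is to maximize
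\[
Q(y)=b^\top y-\sum_{e}\big((By)_e-c_e\big)_+
\]
over $y\in[-1,1]^V$. Our main technical result is proved in Section~\ref{sec:graph}.

\begin{theorem}[Flows with penalized demands]\label{thm:pen}
Given costs $c$, integer demands $b$ with $\|b\|_1\le 2m$, and $k\in[1,m]$, we can compute, with high probability, $f\in\{0,1\}^E$ and $y\in[-1,1]^V$ such that $P(f)-Q(y)\le k$. The work is $m^{1+o(1)}$ and the depth is $m^{o(1)}\sqrt{m/k}$.
\end{theorem}

\subsubsection{Exact Minimum-Cost Flows}

In \emph{unit-capacity minimum-cost flow}, the costs are integers bounded by $\poly(m)$. The task is to minimize $c^\top f$ over $f\in\{0,1\}^E$ with $B^\top f=b$, or to report that no such $f$ exists. By \emph{SSSP} we mean exact single-source shortest paths in a directed graph of size $O(m)$ with nonnegative integer lengths bounded by $\poly(m)$.

\begin{theorem}[Reduction to shortest paths]\label{thm:red}
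For any $k\in[1,m]$, unit-capacity minimum-cost flow can be solved with high probability using $O(k\log m)$ SSSP calls, $m^{1+o(1)}+\Otil(mk)$ further work, and $m^{o(1)}\sqrt{m/k}+\Otil(k)$ further depth.
\end{theorem}

\begin{theorem}[Exact flows below square-root depth]\label{thm:main}
For any fixed $\delta\in(0,7/3]$, unit-capacity minimum-cost flow can be solved with high probability in $m^{1+\delta+o(1)}$ work and $m^{1/2-\delta/14+o(1)}$ depth.
\end{theorem}

Both theorems are proved in Section~\ref{sec:exact}. For example, work $m^{1.14+o(1)}$ gives depth $m^{0.49+o(1)}$. Theorem~\ref{thm:red} treats SSSP as a black box, so progress on parallel shortest paths carries over to flows.

\subsubsection{Matchings and Disjoint Paths}

The standard linear-size reductions give the bounds of Theorem~\ref{thm:main} for maximum bipartite matching, minimum-weight perfect bipartite matching with polynomially bounded integer weights, and maximum sets of arc-disjoint or vertex-disjoint $s$-$t$ paths.

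If a few paths may be missed, the work is almost linear.

\begin{corollary}\label{cor:approx}
If a unit-capacity directed graph has maximum $s$-$t$ flow value $F$, then for $k\in[1,m]$ we can find, with high probability, an integral $s$-$t$ flow of value at least $F-2k$ in $m^{1+o(1)}$ work and $m^{o(1)}\sqrt{m/k}$ depth.
\end{corollary}

In particular, a $(1-\varepsilon)$-approximate maximum matching in a bipartite graph of bounded degree takes almost-linear work and depth $m^{o(1)}\varepsilon^{-1/2}$.

\subsection{Related Work}\label{sec:related}

Bipartite matching has algebraic algorithms of polylogarithmic depth~\cite{MVV}, but their work is at least quadratic. Interior point methods were first used for parallel matching by Goldberg, Plotkin, Shmoys and Tardos~\cite{GPST}. The best published bounds of this kind are $\Otil(m+n^{3/2})$ work and $\Otil(\sqrt n)$ depth on $n$-vertex graphs, due to van den Brand, Gholizadeh, Jiang and de Vos~\cite{BGJV}. They allow general capacities. Approximate flows in \emph{undirected} graphs have almost-optimal parallel algorithms for constant accuracy~\cite{AKL,HJL}. The recent simplifications of almost-linear time exact flow~\cite{KMPS,LW} are sequential.

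The closest precursors of Theorem~\ref{thm:pen} are the $m^{4/3+o(1)}$ time algorithms of Kathuria, Liu and Sidford~\cite{KLS} and of Axiotis, M\k{a}dry and Vladu~\cite{AMV}, which call the solver of~\cite{KPSW}. They come within $k$ units of optimal in about $\sqrt{m/k}$ iterations and finish with augmenting paths, as in~\cite{Mad,CMSV}. That iteration count and that two-stage plan are theirs. Each of their iterations processes the whole graph, for about $m\sqrt{m/k}$ work in total. Our contribution is to reach the same depth with almost-linear total work. We know of no published algorithm for sparse bipartite matching with depth $m^{1-\Omega(1)}$ and work $m^{4/3-\Omega(1)}$.

We also use several known ideas. Our basic step is the extragradient method~\cite{Nem}, analyzed through relative Lipschitzness as in~\cite{CST}. Our regularizer is the hyperbolic entropy of~\cite{GHS}. Updating different parts of an objective at different rates is the idea behind gradient sliding~\cite{Lan}. Preconditioning by a hierarchy of cuts comes from~\cite{Rac,She}, and the last stage is cost scaling in the style of~\cite{GT}.

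\subsection{Overview}\label{sec:overview}

We follow the central path of the logarithmic barrier in $O(\log m)$ phases, each of which halves the barrier parameter $\mu$. Within a phase we relax the optimality conditions slightly and measure flow conservation on a hierarchy of cuts. The result is a nonlinear system
\[
\beta=a+K\sigma(\beta),
\]
with one coordinate for each arc and each cut. The matrix $K$ is sparse and skew-symmetric, and $\sigma$ acts coordinatewise and is monotone. Two separate quantities control the cost of solving this system.

The first is its \emph{size}, essentially $\|\sigma(\beta)\|_1$. The duality gap bounds it by $\Otil(m)$. So for any threshold $q$, only about $m/q$ coordinates are larger than $q$, and the others can be handled by about $q$ explicit steps. In each step the large coordinates, together with those they influence strongly, form a system of the same kind whose size is smaller by a factor of about $q$. We solve it recursively. This inner system is the adaptive preconditioner: it is rebuilt at every step, and it takes in new coordinates by itself when they grow. Making $q$ calls of size $m/q$ keeps the work per level almost linear.

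The second quantity is the \emph{stiffness}, which is the number of steps a fully explicit method would need. It falls by a factor of about $q$ per level, and the recursion stops when it reaches $1$. Hence the depth is essentially the initial stiffness. Flows are bounded by the unit capacities, and we prove a maximum principle that bounds the potentials. Together these give stiffness $\Otil(\mu^{-1/2})$, which is $\Otil(\sqrt{m/k})$ when the duality gap is $k$.

\subsection{Open Questions}\label{sec:open}

Our results fall short of a complete answer in three ways. First, the exact algorithm is not work-efficient. Its extra factor $m^\delta$ comes entirely from the shortest path calls. Second, both the stiffness bound and the last stage need unit capacities, and we do not get below square-root depth for general capacities. Third, our depth depends on $m$ rather than $n$, so on dense graphs the algorithm of~\cite{BGJV} is better.

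\section{Preliminaries}\label{sec:prelim}

We work in the PRAM model. The notation $\Otil$ hides powers of $\log m$, and $m$ is assumed to be large. We write $t_+=\max(t,0)$, and $\clip_q(t)$ for the point of $[-q,q]$ nearest to $t$. Absolute values of vectors and matrices are taken entrywise. We describe the algorithms in exact arithmetic and discuss precision in Appendix~\ref{app}.

\subsection{Flows and Duality}

For an arc $e$ from $v$ to $v'$ we have $(By)_e=y_{v'}-y_v$. Thus $(B^\top f)_v$ is the net inflow at $v$. The \emph{excess} of $f$ is $\chi=B^\top f-b$, and $f$ is \emph{conserving} if $\chi=0$. For $s\in\R^E$ and $f\in[0,1]^E$, let
\[
\slack_s(f)=\sum_e \big((s_e)_+f_e+(-s_e)_+(1-f_e)\big)\ \ge 0 .
\]
Expanding the definitions gives, for every $y\in\R^V$,
\begin{equation}\label{eq:gap}
c^\top f-Q(y)=\slack_{c-By}(f)+y^\top\chi .
\end{equation}
In particular, $P(f)-Q(y)\ge\slack_{c-By}(f)$ when $\|y\|_\infty\le1$.

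\subsection{Subroutines}

We use two known results. For capacities $u$ and a vertex set $S$, let $\partial S$ be the set of arcs with exactly one endpoint in $S$, and let $u(\partial S)=\sum_{e\in\partial S}u_e$. We write $\chi(S)=\sum_{v\in S}\chi_v$.

\begin{theorem}[Congestion approximators and routing~\cite{AKL}]\label{thm:ca}
There are $h,\alpha=\Otil(1)$, both at least $1$, for which the following holds. Let a connected undirected graph have $O(m)$ edges and capacities $u$ in $[1/\poly(m),\poly(m)]$. With high probability, in $\Otil(m)$ work and $\Otil(1)$ depth, we can compute:
\begin{enumerate}
\item a laminar family $\mathcal S$ of nonempty proper vertex subsets that contains all singletons, with each vertex in at most $h$ sets;
\item for any $\chi$ summing to zero, a flow $\xi$ with $B^\top\xi=\chi$ and
\[
\max_e\frac{|\xi_e|}{u_e}\le\alpha\max_{S\in\mathcal S}\frac{|\chi(S)|}{u(\partial S)} .
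\]
\end{enumerate}
\end{theorem}

The next statement combines the trade-off for approximate distances in~\cite{CFR} with the reduction from exact to approximate distances in~\cite{RHM}. We use it only to derive Theorem~\ref{thm:main} from Theorem~\ref{thm:red}.

\begin{theorem}[Shortest paths~\cite{CFR,RHM}]\label{thm:sssp}
For $\rho\in[1,\sqrt n]$, SSSP on $n$ vertices and $m$ arcs can be solved with high probability in $\Otil(m\rho^2+n\rho^4)$ work and $n^{1/2+o(1)}/\rho$ depth.
\end{theorem}

\subsection{Response Functions}

\begin{definition}
A \emph{response function} is a bounded, nondecreasing, Lipschitz function $\sigma:\R\to\R$ with $\sigma'\le1+|\sigma|$ almost everywhere. The \emph{divergence} of any nondecreasing Lipschitz function $\sigma$ is
\[
D(s,t)=\int_t^s\big(\sigma(\tau)-\sigma(t)\big)\,d\tau\ \ge0 .
\]
\end{definition}

A family $\sigma=(\sigma_i)_{i\in I}$ acts coordinatewise on $\R^I$, and its divergence is the sum of the divergences of its coordinates. Appendix~\ref{app} proves the following elementary facts.

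\begin{lemma}\label{lem:div}
Let $\sigma$ be nondecreasing and Lipschitz, and let $s,t\in\R$.
\begin{enumerate}
\item[(i)] If $\sigma'\le\ell$ between $s$ and $t$, then $(\sigma(s)-\sigma(t))^2\le2\ell\, D(s,t)$ and $D(s,t)\le\frac\ell2(s-t)^2$.
\item[(ii)] If $\sigma$ is a response function, then $1+|\sigma(s)|\le e^{|s-t|}(1+|\sigma(t)|)$.
\item[(iii)] If $\sigma$ is a response function and $\theta\in(0,1]$, then
\[
|\sigma(s)|\le2|\sigma(t)|+\theta+\tfrac3\theta\min\{D(s,t),D(t,s)\}.
\]
\end{enumerate}
\end{lemma}

\section{Numerical Methods}\label{sec:num}

\subsection{Skew Systems}

In this section we fix an index set $I=I_1\sqcup I_2$ with $|I|=O(m)$, a number $1\le\kappa=\Otil(1)$, and a skew-symmetric matrix $K\in\R^{I\times I}$. We assume that:
\begin{itemize}
\item every row sum of $|K|$, and hence every column sum, is at most $\kappa$;
\item $K$ vanishes on $I_1\times I_1$ and on $I_2\times I_2$;
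\item every row indexed by $I_1$ has at most $\kappa$ nonzero entries.
\end{itemize}

\begin{definition}
A \emph{system} consists of a vector $a\in\R^I$, response functions $\sigma_i$, and positive numbers $\Lambda_i$ with $\sigma_i'\le\Lambda_i$. Its \emph{solution} is the pair $(\beta^*,z^*)$ such that
\[
\beta^*=a+Kz^*,\qquad z^*=\sigma(\beta^*).
\]
Its \emph{stiffness} is the spectral norm of $\Lambda^{1/2}K\Lambda^{1/2}$, where $\Lambda=\mathrm{diag}(\Lambda_i)$.
\end{definition}

A solution exists by Brouwer's theorem, because $\sigma$ is bounded. It is also unique. Indeed, the difference of two solutions satisfies $\ip{\Delta z}{\Delta\beta}=\ip{\Delta z}{K\Delta z}=0$. Monotonicity then forces $\Delta z=0$, and so $\Delta\beta=0$.

\begin{definition}\label{def:size}
A set $A\subseteq I$ is a \emph{list} for a system if, for every $i\notin A$, we have $|a_i|\le1$ and $\sigma_i=0$ on $[-2,2]$. With this list, the system has \emph{size at most $\nu$} if $\nu\ge1$ and
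\[
|A|+\|a_A\|_1+\|\sigma(0)\|_1+D(0,\beta^*)\le\nu .
\]
\end{definition}

\begin{theorem}[Recursive preconditioning]\label{thm:solve}
Suppose we are given a system and a list, with size at most $\nu$ and stiffness at most $N$, where $\nu,N,\max_i\Lambda_i\le\poly(m)$. Suppose each $a_i$ and $\sigma_i(t)$ can be evaluated in $\Otil(1)$ time. For any constant $C$, we can compute $z$ with $\|z-z^*\|_1\le m^{-C}$ in $(m+\nu+N)\,m^{o(1)}$ work and $(1+N)\,m^{o(1)}$ depth.
\end{theorem}

The rest of this section proves the theorem, with the parameters
\[
q=2^{\lceil\sqrt{\log_2 m}\rceil},\qquad \eta=\frac1{16\kappa q}.
\]

\subsection{Iterative Refinement}

Let $\beta$ be the current iterate and let $z=\sigma(\beta)$. We split $\sigma=\sigma^\ex+\sigma^\im$ into an explicit and an implicit part, both nondecreasing.

If the stiffness is at most $1$, we may use the \emph{trivial splitting}, in which $\sigma^\ex=\sigma$. In general we use the \emph{adaptive splitting}. It is defined by
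\begin{equation}\label{eq:list}
A^\circ=\{i:(|K||z|)_i>\kappa q\}\ \cup\ \{i:|z_i|>q/16\}\ \cup\ \{i:|a_i-\beta_i|>\kappa q\},
\end{equation}
with $\sigma_i^\ex=0$ for $i\in A^\circ$, and $\sigma^\ex_i=\clip_q\circ\,\sigma_i$ for $i\notin A^\circ$. In both splittings, $|\sigma^\ex|\le|\sigma|$ and $|\sigma^\im|\le|\sigma|$.

One step computes a midpoint $\bar\beta$ and then a new iterate $\beta^+$:
\begin{align}
\bar\beta&=(1-\eta)\beta+\eta a+\eta K\big(\sigma^\ex(\beta)+\sigma^\im(\bar\beta)\big),\label{eq:mid}\\
\beta^+&=(1-\eta)\beta+\eta a+\eta K\bar z,\qquad\text{where }\bar z=\sigma(\bar\beta).\label{eq:next}
\end{align}
Equation~\eqref{eq:mid} says that $\bar\beta-\beta$ solves the \emph{child system}
\begin{equation}\label{eq:child}
a^\circ=\eta\big(a-\beta+K\sigma^\ex(\beta)\big),\qquad
\sigma_i^\circ(t)=\eta\,\sigma_i^\im(\beta_i+t),\qquad \Lambda^\circ=\eta\Lambda .
\end{equation}
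Each $\sigma_i^\circ$ is a response function. This is clear for the trivial splitting. For the adaptive splitting we have $|\sigma_i|\le q+|\sigma_i^\im|$, so the slope of $\sigma_i^\circ$ is at most $\eta(1+q)+|\sigma_i^\circ|\le1+|\sigma_i^\circ|$. The stiffness of the child is $\eta$ times that of its parent.

\begin{lemma}\label{lem:kick}
For either splitting, $D(\beta^+,\bar\beta)\le\frac14D(\beta,\bar\beta)$.
\end{lemma}

\begin{proof}
Let $\Delta=\sigma^\ex(\bar\beta)-\sigma^\ex(\beta)$ and $g=\beta^+-\bar\beta=\eta K\Delta$. For the trivial splitting, Lemma~\ref{lem:div}(i) and the stiffness bound give
\[
D(\beta^+,\bar\beta)\le\tfrac12\|\Lambda^{1/2}g\|_2^2\le\tfrac{\eta^2}2\|\Lambda^{-1/2}\Delta\|_2^2\le\eta^2D(\beta,\bar\beta).
\]

Now consider the adaptive splitting. We have $\|\Delta\|_\infty\le2q$, so $\|g\|_\infty\le2\eta\kappa q=1/8$. By Lemma~\ref{lem:div}(ii), the slope of $\sigma_i$ between $\bar\beta_i$ and $\beta_i^+$ is at most $2(1+|\bar z_i|)$. Apply part (i), and then part (iii) with $\theta=1$:
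\begin{equation}\label{eq:kick}
D(\beta^+,\bar\beta)\le\sum_i(1+|\bar z_i|)g_i^2\le2\sum_i(1+|z_i|)g_i^2+\tfrac3{64}D(\beta,\bar\beta).
\end{equation}
By Cauchy--Schwarz, $g_i^2\le\eta^2\kappa\sum_j|K_{ij}|\Delta_j^2$. If $\Delta_j\ne0$, then $j\notin A^\circ$, and so $(|K||z|)_j\le\kappa q$. Therefore
\[
\sum_i(1+|z_i|)g_i^2\le\eta^2\kappa\sum_j\Delta_j^2\big(\kappa+(|K||z|)_j\big)\le2\eta^2\kappa^2q\,\|\Delta\|_2^2 .
\]
The slope of $\sigma^\ex$ is at most $1+q\le2q$, and its divergence is at most $D$. Hence $\|\Delta\|_2^2\le4q\,D(\beta,\bar\beta)$, and the last display is at most $D(\beta,\bar\beta)/32$. Substituting this in~\eqref{eq:kick} completes the proof.
\end{proof}

\begin{lemma}\label{lem:descent}
We have $D(\beta^+,\beta^*)\le(1-\eta)D(\beta,\beta^*)$ and $D(\beta,\bar\beta)\le2D(\beta,\beta^*)$.
\end{lemma}

\begin{proof}
The function $H(\xi)=D(\xi,\beta^*)-D(\xi,\bar\beta)$ is affine with gradient $\bar z-z^*$, and $H(\beta^*)\le0$. Also,
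\[
\beta^+=(1-\eta)\beta+\eta\beta^*+\eta K(\bar z-z^*).
\]
The last term is orthogonal to $\bar z-z^*$, so $H(\beta^+)\le(1-\eta)H(\beta)$. With Lemma~\ref{lem:kick} this gives
\[
0\le D(\beta^+,\beta^*)\le(1-\eta)D(\beta,\beta^*)-\big(\tfrac34-\eta\big)D(\beta,\bar\beta).
\]
Both claims follow, since $\eta\le1/4$.
\end{proof}

\subsection{Size Reduction}

We never store $\beta$ explicitly. Instead we store $\lambda\in[0,1]$ and a sparse vector $w$ such that $\beta=\lambda a+Kw$. If $i\notin A$ and $|(Kw)_i|\le1$, then $\sigma_i(\beta_i)=0$. Hence
\begin{equation}\label{eq:supp}
\supp\sigma(\beta)\subseteq A\cup\{i:|(Kw)_i|>1\},\qquad|\supp\sigma(\beta)|\le\nu+\kappa\|w\|_1 .
\end{equation}
With $\lambda^+=(1-\eta)\lambda+\eta$, we have $\bar\beta=\lambda^+a+K\bar w$ and $\beta^+=\lambda^+a+Kw^+$, where
\begin{equation}\label{eq:w}
\bar w=(1-\eta)w+\eta\sigma^\ex(\beta)+\eta\sigma^\im(\bar\beta),\qquad w^+=(1-\eta)w+\eta\bar z .
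\end{equation}
Put $X=10^5\kappa\nu$. We call the iterate \emph{admissible} if $\|w\|_1\le X$ and $D(\beta,\beta^*)\le4\nu$.

\begin{lemma}\label{lem:l1}
At an admissible iterate, $\|z\|_1\le X/2$ and $\|\bar z\|_1\le X/2$.
\end{lemma}

\begin{proof}
Let $\theta=1/(100\kappa)$. Apply Lemma~\ref{lem:div}(iii) coordinatewise along the sequence $0,\beta^*,\beta,\bar\beta$. The three divergences are at most $\nu$, $4\nu$ and $8\nu$, the last by Lemma~\ref{lem:descent}. Since $\|\sigma(0)\|_1\le\nu$, every $J\subseteq I$ satisfies
\[
\max\big(\|z_J\|_1,\|\bar z_J\|_1\big)\le7\theta|J|+68\nu/\theta=0.07\,|J|/\kappa+0.068X .
\]
First take $J=\supp z$. By~\eqref{eq:supp} we have $|J|\le1.01\kappa X$, so $\|z\|_1\le0.14X$. Next take $J=\supp\bar z$. By~\eqref{eq:supp} and~\eqref{eq:w} we have $|J|\le\kappa(1.15X+\|\bar z\|_1)$. Thus $\|\bar z\|_1\le0.15X+0.07\|\bar z\|_1$, which gives the claim.
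\end{proof}

\begin{lemma}\label{lem:size}
At an admissible iterate with the adaptive splitting, $A^\circ$ is a list for the child system. The child has size at most $\max(1,C_1\kappa\nu/q)$, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $i\notin A^\circ$. Then $|a_i^\circ|\le2\eta\kappa q\le1$. Also $1+|z_i|\le q/8$, so Lemma~\ref{lem:div}(ii) gives $|\sigma_i|\le e^2q/8<q$ on $[\beta_i-2,\beta_i+2]$. Hence $\sigma_i^\circ$ vanishes on $[-2,2]$, and $A^\circ$ is a list.

Since $a-\beta=(1-\lambda)a-Kw$, we have
\[
\sum_i\big(|a_i-\beta_i|-1\big)_+\le\|a_A\|_1+\kappa\|w\|_1\le2\kappa X .
\]
Together with $\|z\|_1\le X$, Markov's inequality shows that each of the three sets in~\eqref{eq:list} has $O(X/q)$ elements. The same bounds give
\[
\|a^\circ_{A^\circ}\|_1\le\eta\big(|A^\circ|+3\kappa X\big)=O(X/q),\qquad\|\sigma^\circ(0)\|_1\le\eta X .
\]
Finally, the child's divergence from $0$ to its solution is at most $\eta D(\beta,\bar\beta)\le8\eta\nu$.
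\end{proof}

To carry out a step we need to multiply by $K$ without touching all of $I$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
After preprocessing $K$ in $\Otil(m)$ work and $\Otil(1)$ depth, we can process any given vector $w$ in $\Otil(1+|\supp w|+\|w\|_1)$ work and $\Otil(1)$ depth. This lists all $i$ with $(|K||w|)_i>1$, and builds a table that returns any $(Kw)_i$ or $(|K||w|)_i$ in $\Otil(1)$ time.
\end{lemma}

\subsection{Recursive Preconditioning}

Let $L\ge0$ be the least integer with $\eta^LN\le1$. Then $L=O(\sqrt{\log m})$. Let $T=\Theta(\eta^{-1}\log^2m)$, with a sufficiently large constant. We call the following procedure with $j=0$.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{Solve}(system, list $A$, level $j$)
\begin{enumerate}
\item Set $\lambda=0$ and $w=0$. Throughout, $\beta$ stands for $\lambda a+Kw$.
\item Repeat $T$ times:
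\begin{enumerate}
\item Compute $z=\sigma(\beta)$.
\item If $j=L$, use the trivial splitting and set $z^\circ=0$. Otherwise use the adaptive splitting and set $z^\circ=\textsc{Solve}(\text{child system},A^\circ,j+1)$.
\item Set $\lambda^+=(1-\eta)\lambda+\eta$ and $\hat w=(1-\eta)w+\eta\sigma^\ex(\beta)+z^\circ$.
\item Compute $\hat z=\sigma(\lambda^+a+K\hat w)$. Replace $(\lambda,w)$ by $(\lambda^+,(1-\eta)w+\eta\hat z)$.
\end{enumerate}
\item Return $\sigma(\beta)$.
\end{enumerate}
\end{minipage}}
\medskip

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Let $\nu_0=\nu$ and $\nu_{j+1}=\max(1,C_1\kappa\nu_j/q)$. Let $\varepsilon_j=m^{-C-jC'}$ for a large constant $C'$, and let $\ell=\max(1,\max_i\Lambda_i)$.

\emph{Accuracy.} We show by downward induction on $j$ that a level-$j$ call on a system of size at most $\nu_j$ has only admissible iterates and has $\ell_1$ error at most $\varepsilon_j$. The initial iterate is admissible.

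Consider an admissible iterate. The exact output of the child is $\eta\sigma^\im(\bar\beta)$. By Lemma~\ref{lem:size} and induction, $\|\hat w-\bar w\|_1\le\varepsilon_{j+1}$. At level $L$ the stiffness is at most $1$ and this error is zero. In both cases,
\[
\|\hat z-\bar z\|_1\le\ell\kappa\,\varepsilon_{j+1}\le1 .
\]
By Lemma~\ref{lem:l1}, the new $w$ again has $\ell_1$ norm at most $X$.

Let $\mathcal E(\beta)=\sqrt{D(\beta,\beta^*)}$. The gradient of $D(\cdot,\beta^*)$ is $\sigma(\beta)-z^*$, and by Lemma~\ref{lem:div}(i) its Euclidean norm is at most $\sqrt{2\ell}\,\mathcal E(\beta)$. So $\mathcal E$ is $\sqrt\ell$-Lipschitz. By Lemma~\ref{lem:descent}, the new iterate has
\[
\mathcal E\le(1-\eta/2)\,\mathcal E(\beta)+\eta\,\ell^{3/2}\kappa^2\varepsilon_{j+1}.
\]
After $t$ steps, therefore, $\mathcal E\le(1-\eta/2)^t\sqrt{\nu_j}+2\ell^{3/2}\kappa^2\varepsilon_{j+1}\le2\sqrt{\nu_j}$. This proves admissibility. The output has $\ell_1$ error at most $\sqrt{2\ell|I|}\,\mathcal E$, which is at most $\varepsilon_j$ by the choice of $T$ and $C'$.

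\emph{Cost of one step.} Each call keeps the tables of Lemma~\ref{lem:local} for $w$, $z$, $\sigma^\ex(\beta)$ and $\hat w$, and it keeps the set $A^\circ$. By~\eqref{eq:child}, any $a_i$ or $\sigma_i(t)$ at level $j$ can be evaluated with $O(1)$ lookups in each ancestor, which takes $\Otil(1)$ time.

By~\eqref{eq:supp}, the supports of $z$ and $\hat z$ lie within $A$ and the lists produced for $w$ and $\hat w$. The set $A^\circ$ lies within $A$ and the lists produced for $w$ and $z$. All the stored vectors have $\ell_1$ norm $O(\kappa\nu_j)$, and their supports have size $\Otil(T\nu_j)$. So one step takes $\Otil(T\nu_j)$ work and $\Otil(1)$ depth, apart from the recursive call.

\emph{Total cost.} There are $T^j$ calls at level $j$. Note that $T=m^{o(1)}$, that $\eta T$ and $T\kappa/q$ are $\Otil(1)$, and that $(\log m)^{O(L)}=m^{o(1)}$. Hence
\[
T^{L+1}\le\eta^{-2}(1+N)(\eta T)^{L+1}=(1+N)\,m^{o(1)},
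\]
which bounds the depth. Likewise,
\[
T^j\nu_j\le T^j+\nu\,(C_1T\kappa/q)^j\le(\nu+N)\,m^{o(1)} .
\]
The work is $\Otil(m)$ for preprocessing plus $\sum_{j\le L}\Otil(T^{j+2}\nu_j)$, as claimed.
\end{proof}

\section{Graph Theoretic Preconditioners}\label{sec:graph}

We now prove Theorem~\ref{thm:pen}. We begin by replacing the penalty with arcs.

Fix $f_e=0$ on arcs with $c_e>2$ and $f_e=1$ on arcs with $c_e<-2$. Delete these arcs and adjust $b$. They add nothing to the slack in~\eqref{eq:gap} for any $y\in[-1,1]^V$, so we may assume that $\|c\|_\infty\le2$ and $\|b\|_1\le4m$.

Let $d_v=1+\deg(v)+|b_v|$. Add a root $o$ with demand $-\sum_vb_v$. For each $v$, add $2d_v$ arcs from $o$ to $v$ and $2d_v$ arcs from $v$ to $o$. These \emph{root arcs} have capacity $1$ and cost $1$. The new graph is connected and has $M=O(m)$ arcs. Until the final rounding, $B$, $b$ and $c$ refer to this graph.

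\subsection{Centered Pairs}

For a flow $f$, let $x=(f,1-f)\in\R^{2M}$ and $u_e=\min(f_e,1-f_e)$. A \emph{dual pair} consists of potentials $y$ with $y_o=0$ and a vector $s=(s^+,s^-)\in\R^{2M}$ with $s^+-s^-=c-By$. For any conserving flow and any dual pair, with no sign conditions,
\begin{equation}\label{eq:affine}
\ip xs=c^\top f-b^\top y+\one^\top s^- .
\end{equation}

\begin{definition}
For $\mu\in(0,1]$, a conserving flow and a dual pair are \emph{$\mu$-centered} if
\[
x_i\ge\mu/25\ \text{ and }\ x_is_i\ge\mu\ \text{ for all }i,\qquad\ip xs\le16M\mu,\qquad\|y\|_\infty\le10 .
\]
\end{definition}

A $1$-centered pair is easy to find. Put flow $1/2$ on each original arc. The excess $\chi_v$ at $v\ne o$ is then at most $d_v$ in absolute value. Cancel it by putting flow $1/2\pm\chi_v/(4d_v)\in[1/4,3/4]$ on the root arcs at $v$. Take $y=0$ and $s^\pm=4+(\pm c)_+$.

Fix $\epsilon=1/25$, and define the increasing function
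\[
\psi(t)=\frac\mu{1-t}-\frac\mu t\qquad(0<t<1).
\]
On the central path, flow is conserved and $c-By+\psi(f)=0$. The next lemma shows that it is enough to meet these conditions approximately.

\begin{lemma}\label{lem:halve}
Let $(f,y,s)$ be $\mu$-centered. Suppose we are given $\tilde f$ with $\mu/25\le\tilde f\le1-\mu/25$, potentials $\tilde y$ with $\tilde y_o=0$ and $\|\tilde y\|_\infty\le10$, and a conserving flow $\hat f$. Suppose that, for every arc $e$,
\[
|\hat f_e-\tilde f_e|\le\epsilon u_e,\qquad|c_e-(B\tilde y)_e+\psi(\tilde f_e)|\le\epsilon\mu/u_e .
\]
Then we can compute a $(\mu/2)$-centered pair in $O(m)$ work and $\Otil(1)$ depth.
\end{lemma}

\begin{proof}
Let $\tilde x=(\tilde f,1-\tilde f)$, $\hat x=(\hat f,1-\hat f)$ and $\tilde s_i=\mu/\tilde x_i$. Then $|\hat x-\tilde x|\le\epsilon x$ and $\tilde s^+-\tilde s^-=-\psi(\tilde f)$. Each arc has a coordinate $i$ with $x_i=u_e$, and hence with $s_i\ge\mu/u_e$. By changing only this coordinate of $\tilde s$, we obtain a dual pair $(\tilde y,\hat s)$ with $|\hat s-\tilde s|\le\epsilon s$.

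Let $G=\ip xs$ and $\hat G=\ip{\hat x}{\hat s}$. By~\eqref{eq:affine}, $\ip{\hat x}s+\ip x{\hat s}=G+\hat G$. Therefore
\[
\hat G\le\ip{\tilde x}{\tilde s}+\epsilon\big(\ip{\tilde x}s+\ip x{\tilde s}\big)+\epsilon^2G
\le2M\mu+\epsilon(G+\hat G+2\epsilon G)+\epsilon^2G .
\]
Since $G\le16M\mu$, this gives $\hat G\le3M\mu$.

Return $\frac34(\hat f,\tilde y,\hat s)+\frac14(f,y,s)$. The new vectors $x$ and $s$ are at least $\frac34\tilde x$ and $\frac34\tilde s$. So their coordinatewise products are at least $9\mu/16$, and the new $x$ is at least $\mu/50$. By~\eqref{eq:affine}, the new gap is $\frac34\hat G+\frac14G\le8M\mu$. The bound on the potentials is preserved.
\end{proof}

\subsection{The Cut System}

Let $(f,y,s)$ be $\mu$-centered, with $\mu\ge1/\poly(m)$. Compute $\mathcal S$ from Theorem~\ref{thm:ca} for the capacities $u$. Put
\[
\gamma=\frac{\epsilon}{4\alpha\,\arsinh(50M/\mu)} .
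\]
We define a system in which $I_1$ is the set of arcs and $I_2=\mathcal S$. Its matrix is
\[
K_{eS}=-K_{Se}=\frac{u_e\,(B\one_S)_e}{\gamma\,u(\partial S)} .
\]
An arc crosses at most $2h$ sets, so the assumptions of Section~\ref{sec:num} hold with $\kappa=2h/\gamma=\Otil(1)$.

For a set $S$, let
\[
a_S=0,\qquad\sigma_S=\clip_{50u(\partial S)/\mu}\circ\,\sinh .
\]
For an arc $e$, let
\[
a_e=-\frac{u_e}{\gamma\mu}\big(c_e-(By)_e+\psi(f_e)\big),
\]
and let $\sigma_e$ be the inverse of
\[
z\ \longmapsto\ \arsinh z+\frac{u_e}{\gamma\mu}\big(\psi(f_e+u_ez)-\psi(f_e)\big).
\]
This map is an increasing bijection from $\{z:0<f_e+u_ez<1\}$ onto $\R$. All the functions $\sigma_i$ are bounded, vanish at $0$, and have slope at most $\sqrt{1+\sigma_i^2}$. So they are response functions. Since $|\sigma_e|\le1/u_e$ and $u(\partial S)\ge\mu/25$, we may take
\[
\Lambda_e=2/u_e,\qquad\Lambda_S=100\,u(\partial S)/\mu .
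\]

\begin{lemma}\label{lem:params}
With the list $A=I$, this system has size $\Otil(m)$ and stiffness $\Otil(\mu^{-1/2})$.
\end{lemma}

\begin{proof}
The vector $r$ with entries $r_i=s_i-\mu/x_i$ is nonnegative, and $a_e=-\frac{u_e}{\gamma\mu}(r_e^+-r_e^-)$. Hence $\|a\|_1\le\ip xr/(\gamma\mu)\le16M/\gamma$.

Let $\tilde f_e=f_e+u_ez_e^*$ and $\tilde x=(\tilde f,1-\tilde f)>0$. Since $\sigma(0)=0$ and $K$ is skew-symmetric,
\[
D(0,\beta^*)\le\ip{z^*}{\beta^*}=\ip{z^*}a=\frac{\ip{x-\tilde x}r}{\gamma\mu}\le\frac{16M}\gamma .
\]
This proves the size bound.

The stiffness is the norm of one off-diagonal block of $\Lambda^{1/2}K\Lambda^{1/2}$. For any vector $t$ on the arcs, Cauchy--Schwarz gives
\[
\sum_S\Lambda_S\Big(\sum_{e\in\partial S}\frac{u_e}{u(\partial S)}\sqrt{\Lambda_e}\,|t_e|\Big)^2
\le\sum_S\sum_{e\in\partial S}\frac{\Lambda_S\,u_e\Lambda_e}{u(\partial S)}\,t_e^2
\le\frac{400h}\mu\|t\|_2^2 .
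\]
So the stiffness is at most $20\gamma^{-1}\sqrt{h/\mu}$.
\end{proof}

\subsection{A Maximum Principle}

Clipping $\sigma_S$ is what keeps the stiffness low. However, a set at which the clip is active could have a large excess. We now show that this never happens at the solution. Define
\begin{equation}\label{eq:decode}
\tilde f_e=f_e+u_ez_e^*,\qquad\phi_S=\frac{\mu z_S^*}{u(\partial S)},\qquad\pi=\sum_{S\in\mathcal S}\phi_S\one_S,\qquad\tilde y=y+\pi-\pi_o\one,
\end{equation}
and let $\chi$ be the excess of $\tilde f$. In these terms, the equation $\beta^*=a+Kz^*$ reads
\begin{equation}\label{eq:kkt}
c_e-(B\tilde y)_e+\psi(\tilde f_e)=-\frac{\gamma\mu}{u_e}\arsinh z_e^*,\qquad\beta_S^*=-\frac{\chi(S)}{\gamma\,u(\partial S)} .
\end{equation}

\begin{lemma}\label{lem:max}
For every arc $e$ and every $S\in\mathcal S$:
\begin{enumerate}
\item[(a)] $|c_e-(B\tilde y)_e+\psi(\tilde f_e)|\le\epsilon\mu/(4u_e)$;
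\item[(b)] $|\chi(S)|\le\epsilon\,u(\partial S)/(4\alpha)$;
\item[(c)] $\|\tilde y\|_\infty\le9$ and $\mu/23\le\tilde f_e\le1-\mu/23$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:kkt}, the choice of $\gamma$, and $|z_e^*|\le1/u_e\le25/\mu$. In particular, the left side of (a) is at most $1$.

Consider a root arc $e$. If $\tilde f_e\le7/8$, then $\psi(\tilde f_e)\le7$, and so $(B\tilde y)_e\le9$. If $\tilde f_e\ge1/8$, then similarly $(B\tilde y)_e\ge-7$. Now suppose $\tilde y_v>9$. Then each root arc into $v$ carries more than $7/8$, and each root arc out of $v$ carries less than $1/8$. So the root arcs bring a net inflow of more than $3d_v/2$. The other arcs and the demand change the excess by at most $d_v$. The case $\tilde y_v<-9$ is symmetric, and we conclude that
\begin{equation}\label{eq:sign}
\tilde y_v>9\ \Rightarrow\ \chi_v>d_v/2,\qquad\qquad\tilde y_v<-9\ \Rightarrow\ \chi_v<-d_v/2 .
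\end{equation}

Add the set $R$ of all vertices to $\mathcal S$ and regard the result as a tree rooted at $R$. Write $S^\uparrow$ for the parent of $S$. Define $p(R)=0$ and $p(S)=p(S^\uparrow)+\phi_S$, so that $p(\{v\})=\pi_v$. Let $W$ be the set of tree nodes with $p>\pi_o+20$, and let $U=\{v:\{v\}\in W\}$. Telescoping along root-to-leaf paths and using $\chi(R)=0$ gives
\[
\chi(U)=\sum_{S\in\mathcal S}\big(\one[S\in W]-\one[S^\uparrow\in W]\big)\,\chi(S).
\]
If the coefficient of $\chi(S)$ is nonzero, then $\phi_S$ is nonzero and has the same sign. By~\eqref{eq:kkt}, $\chi(S)$ is then nonzero and has the opposite sign.

Suppose $W$ is nonempty. Since $\{o\}\notin W$, some coefficient is nonzero, and so $\chi(U)<0$. But each $v\in U$ has $\tilde y_v>y_v+20\ge10$, so~\eqref{eq:sign} gives $\chi(U)\ge0$. This is a contradiction. Hence $p\le\pi_o+20$ everywhere, and symmetrically $p\ge\pi_o-20$.

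It follows that $|\phi_S|\le40$, so no clip is active. Therefore $|\beta_S^*|=\arsinh|z_S^*|\le\arsinh(50M/\mu)$, and~\eqref{eq:kkt} gives (b).

For $v\ne o$, applying (b) to $\{v\}$ gives $|\chi_v|\le\epsilon\cdot5d_v/2<d_v/2$. So~\eqref{eq:sign} yields $\|\tilde y\|_\infty\le9$. Then (a) gives $|\psi(\tilde f_e)|\le21$, and hence $\mu/\min(\tilde f_e,1-\tilde f_e)\le21+2\mu\le23$.
\end{proof}

\subsection{Algorithm and Error Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:pen}]
Start from the $1$-centered pair. While $16M\mu>k$, run the following phase.
\begin{enumerate}
\item Build the cut system and solve it to accuracy $m^{-C}$ by Theorem~\ref{thm:solve}.
\item Define $\tilde f$ and $\tilde y$ from the computed solution as in~\eqref{eq:decode}.
\item Cancel the excess of $\tilde f$ using Theorem~\ref{thm:ca}, and call the result $\hat f$.
\item Apply Lemma~\ref{lem:halve} and halve $\mu$.
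\end{enumerate}
The bounds in Lemma~\ref{lem:max} are stronger than the hypotheses of Lemma~\ref{lem:halve} by additive margins of at least $1/\poly(m)$. By part (c), all the quantities involved are $\poly(m)$-Lipschitz functions of $z$ near $z^*$. So those hypotheses hold when $C$ is a large enough constant.

There are $O(\log m)$ phases, and $\mu=\Omega(k/m)$ in each. By Lemma~\ref{lem:params} and Theorem~\ref{thm:solve}, the total work is $m^{1+o(1)}$ and the total depth is $m^{o(1)}\sqrt{m/k}$. At the end, the right side of~\eqref{eq:affine} is at most $k$.

It remains to round. We may assume that $f$ is exactly conserving and has dyadic entries with $\Otil(1)$ bits (Appendix~\ref{app}). We remove the fractional bits one at a time, starting with the lowest, as in~\cite{Coh}. Because $b$ is integral, every vertex meets an even number of arcs whose lowest remaining bit is $1$. Pair these arcs at each vertex and use list ranking to obtain closed trails, ignoring directions. Around each trail, push the value of that bit in a direction that does not increase the cost. This clears the bit and keeps $f$ in $[0,1]$. The whole rounding takes $\Otil(m)$ work and $\Otil(1)$ depth.

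Now delete the root. The root arcs at $v$ carried at least the absolute value of the excess that results at $v$. So $P(f)$ is at most the cost of the flow before deletion. On the dual side, $s^-\ge(By-c)_+$. Hence $b^\top y-\one^\top s^-$ is at most
\[
Q(y)-\sum_{v\ne o}2d_v\,(|y_v|-1)_+ ,
\]
where $Q$ refers to the graph without the root. The function $Q$ is $d_v$-Lipschitz in $y_v$, so this is at most $Q(\clip_1y)$. Thus $P(f)-Q(\clip_1y)\le k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Give the original arcs cost $0$, and add $m$ return arcs of cost $-1/2$ from $t$ to $s$. Apply Theorem~\ref{thm:pen} with $b=0$. If the result uses $F'$ return arcs, then $-F'/2+\|\chi\|_1\le-F/2+k$.

At each vertex, pair as many used incoming arcs as possible with used outgoing arcs. This splits the flow into closed trails and $\|\chi\|_1/2$ open trails. Between consecutive return arcs on a trail lies an $s$-$t$ trail. So we obtain at least $F'-\|\chi\|_1/2\ge F-2k$ arc-disjoint $s$-$t$ trails.
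\end{proof}

\section{Routing the Remaining Units}\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
If $\sum_vb_v\ne0$ or $\|b\|_1>2m$, the instance is infeasible. Otherwise, join each $v$ to a new vertex by $|b_v|$ suitably directed arcs of cost $2\|c\|_1+1$. An optimum uses these arcs exactly when the original instance is infeasible. So we may assume feasibility, and we let $m$ count the new arcs too. Multiply all costs by $8m$. Let $f^*$ be an optimal flow and $\OPT$ its cost.

We maintain integer potentials $y$ and a number $\Gamma$ with $\OPT-Q(y)\le\Gamma$. Initially $y=0$ and $\Gamma=\max(4m,\|c\|_1)$. While $\Gamma\ge4m$, we run a phase that finds an integral conserving flow $f$ and new potentials with $c^\top f-Q(y)\le\Gamma/2$, and then we halve $\Gamma$. After $O(\log m)$ phases we have $c^\top f-\OPT<8m$, so $f$ is optimal. A phase has two parts.

\emph{Approximate solution.} Let $s=c-By$ and $\Phi=\Gamma/(4k)$. Apply Theorem~\ref{thm:pen} with costs $s/\Phi$. Let $f$ be the returned flow, $\chi$ its excess, and $\pi$ the returned potentials multiplied by $\Phi$. Comparing $f$ with $f^*$ gives
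\[
\slack_s(f)+\Phi\|\chi\|_1\le\slack_s(f^*)+\Gamma/4\le5\Gamma/4 ,
\]
so $\|\chi\|_1\le5k$. The duality gap also gives
\[
\slack_{s-B\pi}(f)\le\Gamma/4,\qquad Q(y+\pi)\ge Q(y)-\Gamma/4 .
\]
Let $y'=y+\lfloor\pi\rfloor$ and $s'=c-By'$. Then $\slack_{s'}(f)\le\Gamma/4+m\le\Gamma/2$.

Define $\tilde c$ by subtracting $s'_e$ from $c_e$ on every arc that contributes to this slack. Because $f$ is integral, such an arc contributes exactly $|s'_e|$. So $\|\tilde c-c\|_1\le\Gamma/2$ and $\slack_{\tilde c-By'}(f)=0$. The latter says that all arcs of the residual graph have nonnegative reduced costs.

\emph{Augmentation.} While $\chi\ne0$, compute the distances $d$ in the residual graph from the vertices of positive excess, using the reduced costs as lengths. Let $t$ be a nearest vertex of negative excess. One is reachable because the instance is feasible. Add $\min(d(v),d(t))$ to each $y'_v$, and push one unit along a shortest path to $t$. To recover the path from distances in parallel, we first replace each length $\ell$ by $|V|\ell+1$.

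Each augmentation keeps $\slack_{\tilde c-By'}(f)=0$ and lowers $\|\chi\|_1$ by $2$. After $O(k)$ augmentations, $f$ is conserving. Then~\eqref{eq:gap} gives $c^\top f-Q(y')\le\|\tilde c-c\|_1\le\Gamma/2$, as required.

We check that the lengths stay polynomially bounded. Let $\tilde Q$ be the dual objective for $\tilde c$. Rounding $\pi$ changes $Q$ by at most $\|b\|_1+m\le\Gamma$. So before the augmentations, $\tilde Q(y')\ge\OPT-3\Gamma$. By~\eqref{eq:gap}, each update raises $\tilde Q(y')$ by at least $d(t)$, and $\tilde Q$ never exceeds $\OPT+\Gamma/2$. Hence each potential changes by $O(\Gamma)$ during the phase.

In total we make $O(\log m)$ calls to Theorem~\ref{thm:pen} and $O(k\log m)$ augmentations. Each augmentation takes one SSSP call, $\Otil(m)$ further work and $\Otil(1)$ further depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:red} with $k=m^{\delta/7}\le m^{1/3}$. Pad the SSSP instances with isolated vertices so that $m\le n=O(m)$, and use Theorem~\ref{thm:sssp} with $\rho=k^{3/2}$. Each call takes $\Otil(mk^6)$ work and $m^{1/2+o(1)}k^{-3/2}$ depth. The total work is $m^{1+o(1)}k^7$, and the total depth is $m^{1/2+o(1)}k^{-1/2}$.
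\end{proof}

\appendix
\section{Deferred Proofs and Numerical Precision}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:div}]
Let $\Delta=|\sigma(s)-\sigma(t)|$. As $\tau$ moves from $t$ to $s$, the value $|\sigma(\tau)-\sigma(t)|$ increases from $0$ to $\Delta$ with slope at most $\ell$. Its integral therefore lies between $\Delta^2/(2\ell)$ and $\ell(s-t)^2/2$. This is (i). Part (ii) holds because $\log(1+|\sigma|)$ is $1$-Lipschitz.

For (iii), let $D$ be either of the two divergences. The slope between $s$ and $t$ is at most $1+|\sigma(t)|+\Delta$. So (i) gives $\Delta^2\le2D(1+|\sigma(t)|+\Delta)$. Hence
\[
\Delta\le2D+\sqrt{2D}+\sqrt{2D|\sigma(t)|}\le2D+\Big(\theta+\frac D{2\theta}\Big)+\Big(|\sigma(t)|+\frac D2\Big),
\]
and the claim follows from $|\sigma(s)|\le|\sigma(t)|+\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
In preprocessing, sort the nonzero entries of each column by absolute value. Given $w$, store it as a sorted array.

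Rows in $I_2$ depend only on entries of $w$ in $I_1$, and each such entry affects at most $\kappa$ rows. So we compute all nonzero values on $I_2$ explicitly, by sorting and summing.

A row in $I_1$ is evaluated on demand with at most $\kappa$ lookups. If $(|K||w|)_i>1$ for such a row, then $|K_{ij}||w_j|>1/\kappa$ for some $j$. For a fixed $j$, the rows with this property form a prefix of the sorted column $j$, of length at most $\kappa^2|w_j|$. We find these prefixes by binary search and test the $\Otil(\|w\|_1)$ candidates.
\end{proof}

\paragraph{Precision.}
Numbers with $\Otil(1)$ bits suffice. The top-level functions $\sigma_e$ are inverses of explicit increasing functions, and we evaluate them by bisection. Each level of~\eqref{eq:child} magnifies evaluation errors by at most $\poly(m)$, and there are $O(\sqrt{\log m})$ levels. So the resulting errors in $\hat w$ and $\hat z$ can be kept below the $\varepsilon_{j+1}$ allowed in the proof of Theorem~\ref{thm:solve}.

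The threshold tests need not be exact. We may use any set $A^\circ$ that contains the set in~\eqref{eq:list} and is contained in the one obtained by halving its three thresholds. This changes only $C_1$. The lists of Lemma~\ref{lem:local} may be enlarged in the same way.

In Section~\ref{sec:graph}, every condition of centeredness is restored with a margin of at least $1/\poly(m)$. After each phase we round to $\Otil(1)$ bits and cancel the tiny remaining excess on root arcs. This keeps the flow dyadic and exactly conserving.

\end{document}
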